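\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Vv}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ninv}{\mathrm{ninv}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}[section]
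\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title{Termination of flips for foliations on klt varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For lc foliations on $\Qq$-factorial klt varieties, we reduce the termination of arbitrary sequences of flips to the termination of ordinary klt flips. The foliations may have any rank and need not be algebraically integrable. Combined with recent results for pairs, our reduction shows that every foliated minimal model program terminates on fourfolds, on fivefolds when the Kodaira dimension is non-negative, and in all dimensions when the foliation is polarized by an ample divisor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

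All varieties are complex and quasi-projective, and all boundaries have rational coefficients.

This paper shows that foliations create no new obstruction to the termination of the minimal model program (MMP). In our main theorem the rank is arbitrary, the leaves may be transcendental, and the extremal rays may be chosen freely.

\begin{thm}[Termination of flips]\label{thm: main}
Let $(X,\Ff,B)/U$ be an lc foliated triple such that $X$ is $\Qq$-factorial klt of dimension $n$. Then a $(K_\Ff+B)$-MMP$/U$ can be run. Assume one of the following.
\begin{enumerate}
\item Every MMP$/U$ for a $\Qq$-factorial klt pair of dimension $\le n$ terminates.
\item The same holds in dimension $\le n-1$, and $K_\Ff+B$ is $\Qq$-linearly equivalent$/U$ to an effective divisor.
\end{enumerate}
Then every $(K_\Ff+B)$-MMP$/U$ terminates.
\end{thm}

Since $\Ff=T_X$ is allowed, the termination conjectures for foliations and for pairs are equivalent. Klt flips terminate in dimension three by \cite{Kaw92}, and on projective fourfolds by the recent preprint \cite{OAI26}. Hence:

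\begin{cor}\label{cor: low}
Let $(X,\Ff,B)$ be a projective lc foliated triple such that $X$ is $\Qq$-factorial klt. If $\dim X\le4$, or if $\dim X=5$ and $\kappa(K_\Ff+B)\ge0$, then every $(K_\Ff+B)$-MMP terminates with a minimal model or a Mori fiber space.
\end{cor}

\noindent\textbf{History on termination for foliations.} The foliated MMP is known for surfaces \cite{McQ08,Bru15} and, under mild hypotheses on singularities, for threefolds \cite{CS20,CS21,SS22,CM24}. In higher dimensions it has been studied for rank one foliations on orbifolds \cite{McQ05}, for smooth foliations of corank one \cite{CS26b}, and for algebraically integrable foliations \cite{ACSS21,CHLX23,LMX25}. Our starting point is the work of Liu, Meng and Xie \cite{LMX25}. They run the MMP for lc algebraically integrable foliations on klt varieties, and prove termination with scaling after adding an ample divisor. We know of no earlier termination theorem for arbitrary lc foliations in any dimension $\ge4$. See \cite{CS26a} for a survey.

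\medskip

\noindent\textbf{Termination with polarizations.} When an ample divisor is added, no termination hypothesis is needed.

\begin{thm}[Termination with polarizations]\label{thm: ample}
Let $(X,\Ff,B)$ be a projective lc foliated triple such that $X$ is $\Qq$-factorial klt, and let $A$ be an ample $\Qq$-divisor. Then a $(K_\Ff+B+A)$-MMP can be run, and every such MMP terminates.
\end{thm}

In this setting, Theorem \ref{thm: ample} removes both the algebraic integrability and the scaling from the termination theorems of \cite{LMX25}. For pairs it is due to Hashizume \cite{Has26} and Hu--Huang \cite{HH26}. Our proof uses the lower semicontinuity of minimal log discrepancies, proved in the recent preprint \cite{Lan26}. Theorem \ref{thm: main} relies on neither \cite{OAI26} nor \cite{Lan26}.

\medskip

\noindent\textbf{Foliated flips and ordinary flips.} Two comparisons with the ambient variety enter the proofs. The first provides the steps of the MMP; compare \cite[Question 6.5]{CS26a}.

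\begin{thm}\label{thm: ray}
Let $(X,\Ff,B)/U$ be an lc foliated triple such that $X$ is $\Qq$-factorial klt. For each $(K_\Ff+B)$-negative extremal ray$/U$ $R$, there is a klt pair $(X,\Theta)$ with $(K_X+\Theta)\cdot R<0$.
\end{thm}

As $\Theta$ depends on $R$, this says nothing about termination. The second comparison shows that, away from finitely many lc centers, one can take $\Theta=B$ for all birational steps.

\begin{thm}\label{thm: normal}
In the situation of Theorem \ref{thm: ray}, assume that no lc center lies in $\Sing X\cup\Sing\Ff\cup\operatorname{Supp}B$. Then $(X,B)$ is klt. If the contraction of $R$ is birational, then $K_\Ff\cdot R=K_X\cdot R$.
\end{thm}

\noindent\textbf{Main difficulties.} The natural plan is special termination \cite{Fuj07}. Its usual proof needs log resolutions, dlt modifications, finiteness of lc centers, and adjunction. We do not have resolutions or dlt modifications for general foliations. There may be infinitely many lc centers, and the leaves which should form the boundary are usually not algebraic. Moreover, restriction to an invariant divisor does not preserve log canonicity, as the weak separatrix of a saddle-node shows.

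\medskip

\noindent\textbf{Idea of the proof.} Campana and P\u aun \cite{CP19} proved that pseudo-effectivity passes from a pair to any foliation on it. We use Wronskians along the leaves to refine this: a boundary component which is not fixed for the pair is not fixed for the foliation. Applied to a divisor computing an ordinary lc threshold, this gives Theorem \ref{thm: ray}. It also lets us replace any divisorial valuation by an extractable one, increasing its foliated log discrepancy arbitrarily little. In this way we extract one lc place at a time.

Theorem \ref{thm: normal} comes from a count of jets. If $K_\Ff-K_X$ were non-trivial on $R$, the Bott connection would produce a limit of jets of $r$-dimensional leaves which is stable under $r+1$ independent vector fields. Such a limit forces an lc center in the singular locus.

Finally, when we restrict to an lc place we remember the connection on its normal bundle. This restores log canonicity, at the price of working with foliations on torus bundles. We restrict until the flips avoid all singular lc centers, and then Theorem \ref{thm: normal} turns them into ordinary flips.

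\medskip

\noindent\textit{Sketch of the paper.} Section \ref{sec: prelim} fixes notation. Section \ref{sec: extension} proves the refinement of \cite{CP19}, and Section \ref{sec: thresholds} applies it to lc thresholds. Section \ref{sec: centers} studies lc centers. Theorem \ref{thm: normal} is proved in Section \ref{sec: normal}, special termination in Section \ref{sec: special}, and the termination theorems in Section \ref{sec: proofs}. Section \ref{sec: further} raises a question.

\section{Preliminaries}\label{sec: prelim}

\subsection{Special notation}
Our conventions on the MMP are those of \cite{KM98,BCHM10}. A \emph{valuation} is a real valuation of the function field which is trivial on the ground field. Valuations carry the topology of pointwise convergence. For a prime divisor $E$ over $X$ we write $E(\cdot)$ for $\ord_E(\cdot)$. We denote by $\sigma_E(D/U)$ the asymptotic order of vanishing \cite{Nak04}. It is lower semicontinuous in the class of $D$.

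\subsection{Twisted foliations}
A \emph{foliation} on a normal variety is a saturated subsheaf of the tangent sheaf which is closed under the Lie bracket.

\begin{defn}
A \emph{twisted foliation} on a normal variety $X$ consists of $\Qq$-Cartier $\Qq$-divisors $L_1,\dots,L_k$ and a $T$-invariant foliation $\Ff$ on the total space $\Pp$ of the torsor under $T=\Gm^k$ attached to Cartier multiples of the $L_i$. Taking further multiples gives a finite \'etale map of torsors, under which invariant foliations correspond, so we ignore this choice. For $k=0$ we recover foliations.

The \emph{rank} $r$ is the rank of $\Ff$ on $\Pp$. The canonical class of $\Ff$ descends to a class $K_\Ff$ on $X$, and we put $N_\Ff:=K_\Ff-K_X$. For a prime divisor $E\subset X$, we set $\epsilon(E)=0$ if its preimage is $\Ff$-invariant and $\epsilon(E)=1$ otherwise. The superscript $\ninv$ denotes the part of a divisor supported on the components with $\epsilon=1$.

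A \emph{twisted triple} $(X,\Ff,B)/U$ also includes a divisor $B\ge0$ with $K_\Ff+B$ $\Qq$-Cartier, and a projective morphism $X\to U$. It is a \emph{foliated triple} if $k=0$. Let $\ft:=T_{\Pp/X}$. We define $\Sing(X,\Ff,B)$ to be the complement of the largest open set over which $X$ is smooth, $B=0$, and both $\Ff$ and $\Ff+\ft$ are subbundles of $T_\Pp$.
\end{defn}

A twisted foliation passes to any birational model once divisors $L_i$ are chosen there. Unless stated otherwise we use pullbacks or birational transforms. The number $\epsilon(E)$ may depend on this choice.

\subsection{Log discrepancies}
Let $K$ be the function field of $X$, and let $t_1,\dots,t_k$ be the coordinates on the generic fiber of $\Pp$. For a non-zero rational section $\eta$ of $mK_\Ff$, $m>0$, and a valuation $v$, put
\[
v(\eta):=\sup\, v\left(\frac{\eta}{(d\log f_1\wedge\dots\wedge d\log f_r|_\Ff)^{m}}\right),
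\]
where $f_1,\dots,f_r\in K^*\cdot t^{\Zz^k}$ make the denominator non-zero. This is a version of Temkin's K\"ahler seminorm \cite{Tem16}, and it does not depend on the $L_i$.

If $\eta$ generates $m(K_\Ff+B)$ at the center of $v$, we put $A_{\Ff,B}(v):=v(\eta)/m$. For $\Ff=T_X$ we write $A_{X,B}$. The triple is \emph{lc} if $A_{\Ff,B}(E)\ge0$ for all prime divisors $E$ over $X$. If $A_{\Ff,B}(E)=0$, then $E$ is an \emph{lc place} and its center is an \emph{lc center}.

\begin{lem}\label{lem: val}
\begin{enumerate}
\item The function $v\mapsto v(\eta)$ is lower semicontinuous.
\item Let $v$ be monomial on a log smooth model, and let $d\log x_1,\dots,d\log x_n$ be a basis of the logarithmic $1$-forms at its center. Then the supremum is attained with the $f_i$ among the $x_j$ and $t_j$. Hence $A_{\Ff,B}$ is a rational piecewise linear function of the weights, and $A_{\Ff,B}(E)=a(E,\Ff,B)+\epsilon(E)$.
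\item Let $\Omega$ be a non-zero rational top form. A non-trivial valuation $v$ with $v(\Omega)<\infty$ is the limit of a net of divisorial valuations $v_i$ with the same center on $X$, such that $v_i(\Omega)\to v(\Omega)$ and $v_i(\eta)\to v(\eta)$.
\item If $X$ is $\Qq$-factorial klt, then $A_{\Ff,B}(E)\le A_{X,B}(E)$ for all $E$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) is clear. (2) holds because the derivations dual to the $d\log x_j$ do not decrease $v$.

For (3), take $m=1$ and write $\Omega\wedge d\log t_1\wedge\dots\wedge d\log t_k=\omega\otimes\eta$, where $\omega$ is an invariant form defining $\Ff$. Let $v(\omega)$ be the supremum of $\min_i v(g_i)$ over all ways of writing $\omega$ as a combination of wedge products of forms $d\log f$, with coefficients $g_i\in K$. This is also lower semicontinuous, and
\[v(\Omega)=v(\omega)+v(\eta).\]
Indeed, multiplying expressions for $\omega$ and $\eta$ gives ``$\ge$''. For ``$\le$'', declare a basis of forms $d\log f$ to be orthonormal. The identity holds for the resulting orders, and these are at most $v$.

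The retractions $v_Y$ of $v$ to log smooth models converge to $v$ \cite{JM12}. For $Y$ high enough they have the same center as $v$, and $v_Y(\Omega)\le v(\Omega)$ by (2). By semicontinuity, both $v_Y(\omega)$ and $v_Y(\eta)$ converge to the expected limits. It remains to approximate the weights by rational ones.

For (4), a local generator $\omega$ of $-N_\Ff$ is a reflexive form on the index one cover of $\Pp$, which is klt. So $E(\omega)\ge0$ by \cite[Theorem 1.4]{GKKP11}.
\end{proof}

If $X$ is affine klt and $K_X\sim_\Qq0$, the valuations centered on $X$ with $A_X(v)\le C$ form a compact set. This follows from (1) and the inequalities $0\le v(f)\le A_X(v)/\lct(f)$ for regular $f$.

\subsection{Extraction of divisors}\label{subsec: extraction}
Let $X$ be klt, $P$ a prime divisor over $X$, and $x$ a point, not necessarily closed, of its center. Let $\fa_k(P)$ be the ideal of functions $f$ with $P(f)\ge k$, and put
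\[\ell_x(P):=\lct_x(\fa_\bullet(P))\le A_X(P).\]
Suppose that $A_X(P)-\ell_x(P)<1$; for example, $P$ computes the lc threshold of an ideal at $x$. By \cite[Corollaries 1.4.3 and 1.3.2]{BCHM10}, $\bigoplus\fa_k(P)$ is finitely generated near $x$. Its Proj is the \emph{extraction} $Y\to X$ of $P$. The variety $Y$ is klt and locally of Fano type over $X$, there is no exceptional divisor other than possibly $P$, the divisor $-P$ is ample$/X$, and $P$ is the preimage of its center.

We call $P$ \emph{plt over $x$} if the extraction exists near $x$ and $(Y,P)$ is plt there. Then $\ell_x(P)=A_X(P)$. By tie-breaking, the lc threshold of an $\fm_x$-primary ideal is computed by a divisor which is plt over $x$ \cite[Proposition 2.10]{LX20}.

Let $\fa_\bullet$ be either $\fa_\bullet(P)$ or the sequence of relative base ideals of a big$/U$ divisor. There is a constant $C$ such that
\begin{equation}\label{eq: uniform}
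E(\fa_k)\le kE(\fa_\bullet)+CA_X(E)
\end{equation}
for all $E$ and all sufficiently large and divisible $k$. Indeed, on a resolution $\fa_\bullet$ is given by the base ideals of a relatively big divisor. Uniform generation of asymptotic multiplier ideals (cf.\ \cite[Theorem 11.2.21]{Laz04}) bounds $E(\fa_k)-kE(\fa_\bullet)$ by the order of $E$ on a fixed effective divisor, and this order is at most $CA_X(E)$.

\section{An extension theorem}\label{sec: extension}

Part (1) of the next theorem is due to Campana and P\u aun. The proof of (2) uses generalized Wronskians, a classical tool of Diophantine approximation. They play the role of Shokurov's saturation condition \cite{Sho03}.

\begin{thm}\label{thm: extension}
Let $(W,\Delta)/U$ be a log smooth lc pair, $M$ a nef$/U$ $\Qq$-divisor, and $\Ff$ a twisted foliation on $W$. Put
\[D_0:=K_W+\Delta+M,\qquad D_1:=K_\Ff+\Delta^{\ninv}+M.\]
\begin{enumerate}
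\item If $D_0$ is pseudo-effective$/U$, then so is $D_1$.
\item If $E$ is a component of $\lfloor\Delta\rfloor$ and $\sigma_E(D_0/U)=0$, then $\sigma_E(D_1/U)=0$.
\end{enumerate}
\end{thm}
\begin{proof}
\noindent\textbf{Step 1}. We make some reductions.

Compactify the torsor to a $(\mathbb P^1)^k$-bundle and add its toric boundary to $\Delta$. This replaces $D_0$ and $D_1$ by their pullbacks. So we may assume that $\Ff$ is an ordinary foliation, and that $\Ff\ne0$.

We may also take $U$ affine. By semicontinuity we may add a small ample divisor to $M$, and then move $M$ into $\Delta$ as a general member, which is not invariant. Now a multiple of $D_0$ has a section, which in case (2) does not vanish on $E$. This section extends to a log smooth compactification after adding the pullback of a large multiple of the hyperplane at infinity of $U$. Thus we may assume that $U$ is a point.

Perturbing again, we may assume that $M=0$. Then $D_1$ is the determinant of the quotient of the orbifold cotangent bundle defined by $\Ff$, and (1) is \cite[Theorem 1.3]{CP19}. For (2) we may further assume that $\lfloor\Delta\rfloor=E$, that $E\not\subset\mathbf B_+(D_0)$, and that the ground field is a countable algebraically closed field $\Bbbk$.

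\medskip

\noindent\textbf{Step 2}. We introduce a cone of initial forms.

A rational section $s$ of $aK_W+bK_\Ff$ has \emph{degree} $(a,b)\in\Zz^2$. Its \emph{weight} is the coefficient of $E$ in $\Div(s)+a\Delta+b\Delta^{\ninv}$. It is \emph{admissible} if this divisor is effective outside $E$. Consider the graded ring associated with the weight filtration on all such sections. It is a Laurent polynomial ring in three variables over $\Bbbk(E)$. By an \emph{element} we mean a non-zero element of this ring which is homogeneous for degree and weight.

Let $\Ss=\{s_1,s_2,\dots\}$ be the set of initial forms of admissible sections. These are the elements of a graded subalgebra. Since $D_0$ is big, every element is a ratio of two members of $\Ss$. Let $\Vv$ be the group of elements modulo $\Bbbk^*$, tensored with $\Qq$ and written additively. Let $\Cc\subset\Vv$ be the cone generated by $\Ss$.

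Let $\Ww$ be the set of linear maps $w\colon\Vv\to\mathbb R$ which are non-negative on $\Ss$ and satisfy the ultrametric inequality for sums of elements of equal degree and weight. Put
\[\Cc^*:=\{y\in\Vv\mid w(y)\ge0\text{ for all }w\in\Ww\}.\]
We claim that for $y\in\Cc^*$ and any positive rational numbers $\delta_1,\delta_2,\dots$,
\begin{equation}\label{eq: closure}
y+\sum\nolimits_{i\le N}\delta_is_i\in\Cc\quad\text{for }N\gg0.
\end{equation}
Put $y_N:=y+\frac12\sum_{i\le N}\delta_is_i$. Suppose that an element $z$ representing a multiple of $y_N$ is integral over $\Bbbk[s_1,\dots,s_N]$. Then some $s_j$ satisfies $s_jz^l\in\Ss$ for all $l\ge0$, and \eqref{eq: closure} follows. Otherwise, for each $N$ there is a discrete valuation $w_N$ which is non-negative on $s_1,\dots,s_N$ and negative on $y_N$. Normalize it by $w_N(y)=-1$. Then $0\le w_N(s_i)\le2/\delta_i$ for $i\le N$. A diagonal subsequence converges to a member of $\Ww$ which is negative on $y$, a contradiction.

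By \eqref{eq: closure} and semicontinuity, if $\Cc^*$ contains an element of degree $(a,b)$ and weight $0$, then $\sigma_E(aD_0+bD_1)=0$. So it is enough to find such elements with $a$ fixed and $b\to\infty$.

\medskip

\noindent\textbf{Step 3}. We show that $\Cc^*$ is stable under Wronskians.

Call a section \emph{balanced} if its degree is $(j,-j)$. These are the rational sections of the powers of $-N_\Ff$, so $\Ff$ acts on them by Lie derivative. This is the flat Bott connection. Let $\partial_1,\dots,\partial_r$ be a rational basis of $\Ff$, and let $\eta$ be dual to $\partial_1\wedge\dots\wedge\partial_r$. Fix $m$, and put $N=\binom{m+r}{r}$ and $l=mN/(r+1)$. For balanced $g_1,\dots,g_N$ and any section $\theta$, put
\[\Wr(g_1\theta,\dots,g_N\theta):=\det(\partial^\beta g_i)_{|\beta|\le m}\;\theta^N\eta^l.\]
This is the determinant of the $m$-jets along the leaves, so it depends neither on the basis nor on the factor $\theta$.

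The Wronskian of admissible sections is admissible. Indeed, $\Ff$ and its Bott connection are regular at the general point of a prime divisor $P\neq E$. If $P$ is not invariant, all the sections may have poles of the same order along $P$, and we absorb these poles into $\theta$. If $P$ is invariant, the $\partial_i$ do not increase pole orders.

Now choose the $\partial_i$ to be a basis of $\Ff\cap T_W(-\log E)$ at the generic point of $E$. They do not decrease weights, so the weight of a Wronskian is at least the sum of the weights of its entries. Call a tuple $f=(f_1,\dots,f_r)$ of balanced sections \emph{independent} if $d\log f_1\wedge\dots\wedge d\log f_r|_\Ff$ has weight $0$. In that case let $J(f)$ be the initial form of $df_1\wedge\dots\wedge df_r|_\Ff$. Both notions depend only on the initial forms of the $f_i$. Up to a non-zero constant,
\[\Wr\bigl((gf^\alpha)_{|\alpha|\le m}\bigr)=g^N(df_1\wedge\dots\wedge df_r|_\Ff)^l.\]
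Changing the entries by terms of higher weight does not change the initial form of the right side. Therefore, for elements $g$ and $f_i$,
\begin{equation}\label{eq: wr}
gf^\alpha\in\Ss\text{ for all }|\alpha|\le m\quad\Longrightarrow\quad g^NJ(f)^l\in\Ss.
\end{equation}

We deduce that for $y\in\Vv$ and rational $h>0$,
\begin{equation}\label{eq: push}
y,\ y+hf_1,\dots,\ y+hf_r\in\Cc^*\quad\Longrightarrow\quad y+\tfrac{h}{r+1}J(f)\in\Cc^*.
\end{equation}
Fix $w\in\Ww$. By \eqref{eq: closure}, after changing $w(y)$ arbitrarily little we may assume that the $r+1$ points lie in $\Cc$. Choose $p$ such that $ph\in\Zz$ and their $p$-th multiples lie in $\Ss$. Choose $s\in\Ss$ with $sf^\beta\in\Ss$ whenever $0\le\beta_i<ph$. For each $e>0$, \eqref{eq: wr} applies to $g=s+epy$ and $m=eph$. Apply $w$, divide by $Nep$, and let $e\to\infty$. This proves \eqref{eq: push}.

The same argument works for $T_W$ in place of $\Ff$, with $f_1,\dots,f_n$ of degree $(0,0)$ and $J(f)$ of degree $(1,0)$.

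\medskip

\noindent\textbf{Step 4}. Call $w\in\Ww$ \emph{saturated} if $w(J(f))\ge0$ for every independent tuple $f$ with all $w(f_i)\ge0$, both for $\Ff$ and for $T_W$. We show that for each $q\in\Vv\setminus\Cc^*$ there is a saturated $w$ with $w(q)<0$.

Choose $w_0\in\Ww$ and $\delta_i>0$ with $w_0(q)+\sum\delta_iw_0(s_i)<0$. Let $V_N$ be the real span of $s_1,\dots,s_N$, and let $\Cc_N\subset V_N$ be the closed cone cut out by $\Ww$. It has non-empty interior and does not contain $q_N:=q+\sum_{i\le N}\delta_is_i$. A closed convex set with interior is the intersection of its tangent half-spaces \cite[Theorem 18.8]{Roc70}. So for $N\gg0$ there is a boundary point $z$ at which $\Cc_N$ has a unique supporting functional $\lambda_N$ up to scale, and such that $\lambda_N(q_N)<0$.

The functional $\lambda_N$ spans an extremal ray of the dual cone. Hence it is a limit of restrictions of members of $\Ww$. Normalize it by $\lambda_N(q)=-1$. As in Step 2, a subsequence converges to some $w\in\Ww$ with $w(q)=-1$.

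Let $f$ be independent, and let $N$ be so large that $f_i,J(f)\in V_N$. Take a rational $y\in V_N$ such that $\lambda_N$ is positive on $y$ and on all $y+f_i$. For small rational $h>0$, the points $z+hy$ and $z+h(y+f_i)$ are interior to $\Cc_N$. Apply \eqref{eq: push} to rational approximations of $z+hy$. This gives $(r+1)\lambda_N(y)+\lambda_N(J(f))\ge0$. Thus
\[\lambda_N(J(f))\ge-(r+1)\max\{0,-\lambda_N(f_1),\dots,-\lambda_N(f_r)\},\]
and similarly for $T_W$. In the limit, $w$ is saturated.

\medskip

\noindent\textbf{Step 5}. We construct the required elements.

Let $\Ff_E$ be the foliation induced on $E$. It has rank $r-\epsilon(E)$. By taking residues, elements of weight $0$ and degree $(a,b)$ are rational sections of $aK_E+bK_{\Ff_E}$. This identification respects Bott connections. Since $E\not\subset\mathbf B_+(D_0)$, there is $\rho\in\Ss$ of weight $0$ and degree $(m_0,0)$ with $m_0>0$. For a prime divisor $V$ over $E$, put
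\[a(V):=\min\{1,V(\rho)/m_0\}.\]
As $(E,(\Delta-E)|_E)$ is klt, we have $a(V)>0$, and $\Phi:=\sum(1-a(V))V$ is a finite sum. On every sufficiently high log smooth model $\pi\colon E'\to E$, the divisor $K_{E'}+\Phi$ is $\Qq$-effective. By (1), $K_{\Ff_{E'}}+\Phi^{\ninv}$ is pseudo-effective.

Let $H$ be $n$ times a very ample divisor on $E$, and let $m>0$ be such that $m\Phi$ is integral. Nadel vanishing and the usual Hilbert polynomial argument give
\[H^0\bigl(E',K_{E'}+m(K_{\Ff_{E'}}+\Phi^{\ninv})+\pi^*H\bigr)\ne0.\]
These finite-dimensional spaces decrease as $E'$ gets higher, so they share a non-zero section $\varsigma_m$. By Serre vanishing there is a fixed $\theta$ such that $\theta h$ belongs to $\Ss$, with weight $0$ and degree $(m_1,0)$, for every non-zero $h\in H^0(E,H)$. Then $q_m:=\theta\varsigma_m$ has weight $0$ and degree $(m_1+1,m)$.

\medskip

\noindent\textbf{Step 6}. We conclude by proving that $w(q_m)\ge0$ for every saturated $w$.

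Let $u:=w|_{\Bbbk(E)}$. Choose $h\in H^0(E,H)$ not vanishing at the center of $u$. It is enough to show that $w(s)\ge0$ for $s:=\varsigma_m/h$.

If $u$ is non-trivial, there are elements $f_0$ of degree $(0,0)$ and non-zero weight with $w(f_0)\ge0$ arbitrarily small. We use $f_0$ as an extra entry for $T_W$, and also for $\Ff$ when $\epsilon(E)=1$. Saturation then gives
\begin{equation}\label{eq: sat}
w(d\log f_1\wedge\dots\wedge d\log f_p)\ge-\sum w(f_i)\qquad\text{if all }w(f_i)\ge0.
\end{equation}
This holds for top forms on $E$ with $f_i\in\Bbbk(E)^*$, and for top forms on $\Ff_E$ with $f_i$ balanced of weight $0$.

\emph{Case 1: $u=c\cdot\ord_V$ is divisorial.} Let $\Omega_V$ and $\eta_V$ be rational sections of $K_E$ and $K_{\Ff_E}$ with $V(\Omega_V)=V(\eta_V)=0$. Put $\alpha:=w(\Omega_V)$ and $\beta:=w(\eta_V)$. By construction,
\[w(s)\ge c+mc\,\epsilon(V)a(V)+\alpha+m\beta.\]
Apply \eqref{eq: sat} to a local equation $y$ of $V$ together with units. This gives $\alpha\ge-c$. Since also $w(\rho)\ge0$, we get $\alpha\ge-c\,a(V)$.

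If $V$ is invariant, \eqref{eq: sat} with units gives $\beta\ge0$. Suppose that $V$ is not invariant. If $\beta=\alpha$, we are done. Otherwise, consider $\omega:=\Omega_V/\eta_V$. It generates $-N_{\Ff_E}$ along $V$, so $d\log\omega$ is regular there. As $w(\omega)\neq0$, we can choose $f_1=y^j\omega^i$ with $j\ne0$ and $w(f_1)\ge0$ arbitrarily small. Since $d\log f_1$ has residue $j$, \eqref{eq: sat} gives $\beta\ge0$. In all cases $w(s)\ge0$.

\emph{Case 2: $u$ is trivial.} Then $w$ has constant values $\alpha$ and $\beta$ on the rational sections of $K_E$ and $K_{\Ff_E}$, and $\alpha\ge0$ because $w(\rho)\ge0$. If $\epsilon(E)=0$, saturation gives $\beta\ge0$. If $\epsilon(E)=1$ and $\beta\ne\alpha$, the same follows by using the extra entry $x^j\omega^i$ as above, where $x$ is a local equation of $E$. So $w(s)=\alpha+m\beta\ge0$.

\emph{Case 3: $u$ is neither trivial nor divisorial.} Choose $g$ with $u(g)>0$. Any $f_i\in\Bbbk(E)^*$ can be written as $f_i'g^{k_i}$ with $0\le u(f_i')<u(g)$. Expanding the wedge product and using \eqref{eq: sat}, we get
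\[w(d\log f_1\wedge\dots\wedge d\log f_p)\ge-p\,u(g).\]
Hence $u(\Omega)<\infty$ for a top form $\Omega$. A discrete valuation of finite log discrepancy is divisorial, as one sees by blowing up its centers. So the value group of $u$ is dense, and $u(g)$ can be taken arbitrarily small. Writing $s=\Omega\eta^m$, we obtain $w(s)\ge u(\Omega)+mu(\eta)$. The right side is non-negative for divisorial valuations centered in $\{h\ne0\}$, hence for $u$ by Lemma \ref{lem: val}(3).
\end{proof}

\section{Lc thresholds and extremal rays}\label{sec: thresholds}

In this section we apply Theorem \ref{thm: extension} to divisors computing ordinary lc thresholds.

\begin{lem}\label{lem: key}
Let $(X,\Ff,B)/U$ be a twisted triple with $X$ klt, and let $E$ compute $c=\lct(X;\fa)$. Let $\pi\colon W\to X$ be a log resolution containing $E$, with $\fa\Oo_W=\Oo_W(-F)$. Let $M$ be a $\Qq$-Cartier divisor such that $K_X+M$ and $\pi^*M-cF$ are nef$/U$. Define $G=\sum G_PP$ on $W$ by
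\[G_P:=cP(\fa)-A_{\Ff,B}(P)+\epsilon(P)\min\{1,A_X(P)-cP(\fa)\}.\]
Here the pullbacks of the $L_i$ may be changed by exceptional divisors. Then $\pi_*G\ge0$ and
\[\sigma_E\bigl(\pi^*(K_\Ff+B+M)-G\,/\,U\bigr)=0.\]
In particular, $\sigma_E(K_\Ff+B+M/U)\le A_X(E)-A_{\Ff,B}(E)$.
\end{lem}
\begin{proof}
Let $\Delta$ be the positive part of $cF-K_{W/X}$. Then $K_W+\Delta+(\pi^*M-cF)$ is the sum of $\pi^*(K_X+M)$ and an effective divisor not containing $E$. Theorem \ref{thm: extension} applies, and its divisor $D_1$ equals $\pi^*(K_\Ff+B+M)-G$. The definition gives $\pi_*G\ge B$. So the negative part of $G$ is exceptional, and the last assertion follows from $G_E=A_X(E)-A_{\Ff,B}(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ray}]
We allow $\Ff$ to be twisted. Put $D:=K_\Ff+B$ and choose $\gamma\in R$ with $D\cdot\gamma=-1$. We may assume that $K_X\cdot\gamma\ge0$. Choose a rational $c_1$ with $-1<2K_X\cdot\gamma-c_1<0$. We claim that there is a $\Qq$-divisor $L$ such that $L\cdot\gamma<-\frac12$ and the divisors
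\[M:=L-D,\qquad K_X+M,\qquad K_X+M+c_1L\]
are ample$/U$. On a compact slice of $\overline{NE}(X/U)$ through $\gamma$, the ampleness conditions say that $L>f$, where $f$ is a continuous function with $f(\gamma)<-\frac12$. At an extreme point of a compact convex set, a continuous function equals the infimum of its affine majorants. This proves the claim.

By Theorem \ref{thm: extension}(1), applied on a resolution with $M$ slightly decreased, $L=D+M$ is big$/U$. Let $\fa_k$ be the relative base ideal of $kL$, and put $c:=k\lct(X;\fa_k)$. If $c>c_1$ for some $k$, a general $\Theta\sim_{\Qq,U}c_1L$ has the required properties.

Otherwise, let $E$ compute the threshold. Lemma \ref{lem: key} for $M+cL$, together with $A_{\Ff,B}(E)\ge0$, gives $(1+c)\sigma_E(L/U)\le A_X(E)$. By \eqref{eq: uniform},
\[A_X(E)=\frac ckE(\fa_k)\le c\,\sigma_E(L/U)+\frac{cC}kA_X(E)\le\Bigl(\frac{c_1}{1+c_1}+\frac{c_1C}{k}\Bigr)A_X(E).\]
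This is impossible for large $k$.
\end{proof}

By \cite{BCHM10}, the contraction of $R$ exists and is of Fano type, and the flip exists when the contraction is small. After a birational step the variety is again $\Qq$-factorial klt, and the triple is again lc by the negativity lemma. So the MMP can be run.

\begin{lem}\label{lem: replace}
Let $(X,\Ff,B)$ be a twisted triple with $X$ klt. Let $P$ be a prime divisor over $X$, and $x$ a point of its center. Put $\fa_\bullet:=\fa_\bullet(P)$ and $\ell:=\ell_x(P)$. For large and divisible $k$, let $E_k$ be any divisor computing $\lct_x(\fa_k)$, and put $v_k:=\ord_{E_k}/E_k(\fa_\bullet)$. Then $v_k\ge\ord_P$ on $\Oo_{X,x}$, $A_X(v_k)\to\ell$, and
\[\limsup A_{\Ff,B}(v_k)\le A_{\Ff,B}(P)-\epsilon(P)\min\{1,A_X(P)-\ell\}.\]
If $P$ is exceptional, $\epsilon(P)$ may be computed with any choice of the $L_i$.
\end{lem}
\begin{proof}
Put $c:=\lct_x(\fa_k)$, so that $ck\to\ell$. By \eqref{eq: uniform}, $E_k(\fa_\bullet)>0$ and $ck\le A_X(v_k)\le ck/(1-cC)$. The inequality $v_k\ge\ord_P$ holds by our normalization.

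Apply Lemma \ref{lem: key} with $M=0$, with $U=X$ a small affine neighborhood of $x$, and with $P\subset W$. We get rational functions $g$ and integers $m>0$ such that $\Div_W(g)\ge mG$ and $E_k(g)/m$ is arbitrarily close to $G_{E_k}$. They are regular on $X$, because $\pi_*G\ge0$. So $v_k(g)\ge P(g)\ge mG_P$, and therefore
\[A_X(v_k)-A_{\Ff,B}(v_k)\ge ck-A_{\Ff,B}(P)+\epsilon(P)\min\{1,A_X(P)-ck\}.\qedhere\]
\end{proof}

If $\fa_\bullet(P)$ is finitely generated, we can take $E_k$ constant. Thus, if in addition the triple is lc and $P$ is an lc place, \emph{every divisor computing $\ell_x(P)$ is an lc place}.

\section{Lc centers}\label{sec: centers}

In this section $(X,\Ff,B)$ is an lc twisted triple with $X$ klt, and $I$ is the ideal of $\Sing(X,\Ff,B)$.

\subsection{Divisorial lc places}
The next lemma is the main step of \cite{Xu20}. We recall the argument because we need non-closed points.

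\begin{lem}\label{lem: xu}
Let $v_i$ be divisorial valuations centered at $x$, each computing the lc threshold of an ideal at $x$, with $v_i(\fm_x)=1$ and $A_X(v_i)\le C$. Then a subsequence converges to a quasi-monomial valuation.
\end{lem}
\begin{proof}
View $x$ as a closed point of a variety over a subfield of $\Oo_{X,x}$, and extend scalars to the algebraic closure of that subfield. By boundedness of complements \cite[Theorem 1.8]{Bir19}, $v_i$ is an lc place of an lc pair $(X,\frac1N\Div g_i)$ with $N$ fixed. For a fixed $l>NC$, it then computes the lc threshold of $(g_i)+\fm_x^l$. These ideals lie in a Hilbert scheme of finite type.

Pass to a subsequence which converges to the generic point of a subvariety of this scheme. After a generically finite base change there is a fiberwise log resolution. We may assume that the $v_i$ are monomial along the fibers of one stratum, and that their weights converge. The limit weights define an Abhyankar valuation on the generic fiber, whose restriction to the function field of $X$ is $\lim v_i$. This restriction is Abhyankar, hence quasi-monomial.
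\end{proof}

\begin{prop}\label{prop: place}
Suppose that a non-trivial valuation $w$ centered at $x$ satisfies $A_X(w)<\infty$ and $A_{\Ff,B}(w)\le0$. Then $x$ is the center of an lc place which is plt over $x$.
\end{prop}
\begin{proof}
Let $a$ be the infimum of $A_X(w)/w(\fm_x)$ over all such $w$. By Lemmas \ref{lem: val}(3) and \ref{lem: replace}, there are $v_i$ as in Lemma \ref{lem: xu} with $\limsup A_X(v_i)\le a$ and $A_{\Ff,B}(v_i)\to0$. So $a$ is attained by a quasi-monomial valuation.

Near its weight vector, and within the smallest rational subspace containing that vector, the functions $A_{\Ff,B}$, $A_X$ and $v\mapsto v(\fm_x)$ are linear. The first is non-negative, so it vanishes there. Then $A_X(v)-a\,v(\fm_x)$ is non-negative, so it vanishes too. Hence $a$ is attained by an lc place $P$.

Apply Lemma \ref{lem: replace} to $P$ and take a limit point of the $v_k$. The definition of $a$ gives $\ell_x(P)\ge aP(\fm_x)=A_X(P)$. So $\fa_\bullet(P)$ is finitely generated near $x$. Choose a divisor which computes $\ell_x(P)$ and is plt over $x$. It is an lc place.
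\end{proof}

\subsection{Thickening a leaf}
Valuations with small $A_{\Ff,B}$ may approach a formal leaf, in which case $A_X$ tends to infinity. The next lemma restores compactness. The linear estimate in its proof is the residue characteristic zero case of a theorem of Dwork and Robba \cite{DR80}.

\begin{lem}\label{lem: thicken}
Assume that $X$ is affine, that the torsor is trivial, and that $K_X\sim_\Qq K_\Ff+B\sim_\Qq0$. There is a constant $C$ with the following property. For each divisorial $v$ centered on $X$ with $v(I)=1$, there is a valuation $v'$ such that $0\le v'\le v$ on $\Oo(X)$ and
\[v'(I)=1,\qquad A_{\Ff,B}(v')\le A_{\Ff,B}(v),\qquad A_X(v')\le A_{\Ff,B}(v)+C.\]
\end{lem}
\begin{proof}
We can extend $v$ to $\Pp$, construct $v'$ there, and restrict it to $K$, since restriction does not increase log discrepancies. So assume that $\Ff$ is an ordinary foliation, of corank $q$. Below, $C$ denotes constants independent of $v$.

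Cover $X\setminus V(I)$ by finitely many sets $\{h\neq0\}$ with $h\in I$, each having \'etale coordinates $x_1,\dots,x_r,y_1,\dots,y_q\in\Oo(X)$ in which $\Ff$ is defined by a vector of forms $\theta=dy-G\,dx$. Choose one with $v(h)\le C$.

Let $f_1,\dots,f_r$ attain the supremum defining $A_{\Ff,B}(v)$, and let $\partial_1,\dots,\partial_r\in\Ff$ be dual to the $d\log f_i$. These derivations commute. They do not decrease $v$, by Cramer's rule. The homomorphism
\[\phi\colon K\to K[[z_1,\dots,z_r]],\qquad\phi(g)=\sum\partial^\alpha(g)z^\alpha/\alpha!\]
parametrizes the leaf through the generic point, and $\phi(g)/g$ is a unit of $\Oo_v[[z]]$. We extend $v$ to power series with bounded coefficients by taking the minimum over the coefficients.

\medskip

\noindent\textbf{Step 1}. We bound the linear holonomy.

Define matrices $G_\alpha$ by the Lie derivatives $\partial^\alpha\theta=G_\alpha\theta$. The linearization of $dy=G\,dx$ along the leaf has fundamental matrix $Y=\sum G_\alpha z^\alpha/\alpha!$, and $\partial_z^\alpha Y=\phi(G_\alpha)Y$. The $\partial_i$ preserve the lattice of logarithmic forms at $v$. So $Y$ has bounded coefficients, and $\det Y$ is a unit of $\Oo_v[[z]]$. For $|\alpha|=1$, the matrix $G_\alpha$ is $\partial_yG\cdot\partial_i(x)$. Hence $v(G_\beta)\ge-C$ for $|\beta|<q$.

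The $K$-span of the entries of a row of $Y$ has a basis in $\Oo_v[[z]]$ with linearly independent reductions. Some generalized Wronskian of these reductions, involving derivatives of order $<q$, is non-zero. By Cramer's rule, every derivative of the row is a combination of its derivatives of order $<q$, with coefficients of valuation $\ge0$. Multiplying by $Y^{-1}$, we get $v(G_\alpha)\ge-C$ for all $\alpha$. Thus $v(Y)\ge-C$ and $v(Y^{-1})\ge-C$.

\medskip

\noindent\textbf{Step 2}. We add the nearby leaves.

Let $\tau\in K$ be a large fixed power of $h$. By the formal Frobenius theorem, there is a homomorphism $\Phi\colon\Oo(X)\to K[[z,\zeta_1,\dots,\zeta_q]]$ extending $\phi$, with the $z$-directions tangent to $\Ff$, such that
\[\Phi(x)=\phi(x),\qquad\Phi(y)=\phi(y)+\tau Yu,\qquad u(0,\zeta)=\zeta.\]
By Taylor's formula, $u$ satisfies
\[\partial_{z_i}u=\tau^{-1}Y^{-1}\sum_{|\alpha|\ge2}\phi\bigl(\partial_y^\alpha G\cdot\partial_i(x)\bigr)(\tau Yu)^\alpha/\alpha!.\]
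The terms of degree $e\geq 2$ in $u$ have coefficients of valuation at least $(e-1)v(\tau)-Ce\ge0$. As the residue characteristic is zero, $u$ has coefficients in $\Oo_v$. Taylor's formula now gives $v(\Phi(g)-\phi(g))>v(h)\geq1$ for all $g\in\Oo(X)$.

Put $v':=v\circ\Phi$. Then $0\le v'\le v$ and $v'(I)=1$. The derivations $\partial_z$ and $\partial_\zeta$ do not decrease $v$. So the $v'$-order of a top form on $\Ff$, or on $X$, is at most the valuation of the coefficient of its pullback with respect to $dz$, or $dz\wedge d\zeta$. That valuation is at most the valuation of the constant term. The constant terms give the two remaining inequalities.
\end{proof}

\subsection{Finiteness and adjunction}
Let $\Sigma(X,\Ff,B)$ be the union of the lc centers contained in $\Sing(X,\Ff,B)$.

\begin{thm}\label{thm: centers}
\begin{enumerate}
\item $\Sigma(X,\Ff,B)$ is a finite union of lc centers. If it is empty, there is $\delta>0$ with $A_{\Ff,B}(E)\ge\delta E(I)$ for all $E$.
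\item Let $P$ be an lc place which is plt over the generic point of its center. The points of its center over which $P$ is not plt form a finite union of lc centers.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $\Sigma'$ be the set of points having no neighborhood on which such a $\delta$ exists. It is closed and contains $\Sigma(X,\Ff,B)$. Let $x$ be a generic point of $\Sigma'$. Every neighborhood of $x$ contains centers of divisorial valuations with $v(I)=1$ and $A_{\Ff,B}(v)$ arbitrarily small. Apply Lemma \ref{lem: thicken} and take a limit point $w$ of the resulting net. Then $w(I)=1$, $A_X(w)<\infty$, $A_{\Ff,B}(w)\le0$, and the center of $w$ specializes to $x$. By Proposition \ref{prop: place}, this center lies in $\Sigma(X,\Ff,B)$. So it equals $x$.

(2) The set is closed. Let $x$ be one of its generic points. Suppose that $\ell_x(P)=A_X(P)$. Then $P$ can be extracted near $x$, and $\ell_x(P)$ is also computed by a divisor with center $x$. This divisor is an lc place.

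Otherwise choose $\ell_x(P)<c<A_X(P)$. The multiplier ideal $\mathcal J$ of $\fa_\bullet(P)^c$ is $\fm_x$-primary at $x$. The valuations of Lemma \ref{lem: replace} satisfy $v_k(\mathcal J)\ge c-A_X(v_k)$. So a limit point of the $v_k$ is centered at $x$, and Proposition \ref{prop: place} applies.
\end{proof}

\begin{lem}[Adjunction]\label{lem: adjunction}
Let $(Y,S)$ be plt with $S$ a $\Qq$-Cartier prime divisor. Let $(Y,\Ff,\epsilon(S)S+B)$ be an lc twisted triple. Then there is an lc twisted triple $(S,\Ff_S,B_S)$ with
\[(K_\Ff+\epsilon(S)S+B)|_S\sim_\Qq K_{\Ff_S}+B_S.\]
The construction is local on $Y$. If the coefficients of $B$ lie in a DCC set, those of $B_S$ lie in a DCC set depending only on it.
\end{lem}
\begin{proof}
Use the torsor on $S$ given by $L_1|_S,\dots,L_k|_S$ and $S|_S$. Invariant vector fields on $\Pp$ which are logarithmic along $S$ restrict to invariant vector fields on this torsor. Let $\Ff_S$ be spanned by the restrictions of those in $\Ff$. It again has rank $r$. Define $B_S$ by requiring that local generators $\eta$ of $m(K_\Ff+\epsilon(S)S+B)$ restrict to local generators of $m(K_{\Ff_S}+B_S)$.

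Let $V$ be a prime divisor over $S$. Choose a smooth model of $Y$ on which $S=\{x_1=0\}$ and $V=\{x_1=x_2=0\}$ generically. Let $v_\delta$ be monomial with weights $(1,\delta)$. Since $x_1$ restricts to a coordinate on the torsor, Lemma \ref{lem: val}(2) gives $v_\delta(\eta)=\delta V(\eta|_S)$ for small $\delta$. So $A_{\Ff_S,B_S}(V)\ge0$.

Now let $V\subset S$. Near the generic point of $V$, the index one cover of $Y$ with respect to $S$ is smooth, and so is the preimage of $S$. On this cover, a generator of the determinant of $\Ff\cap T_\Pp(-\log S)$ restricts to a regular polyvector field, vanishing to some order $e\ge0$ over $V$. Hence
\[A_{\Ff_S,B_S}(V)=\frac1p\Bigl(\epsilon(V)-e-\sum e_ib_i\Bigr),\]
where $p$ is the ramification index, the $b_i$ are the coefficients of $B$, and $e_i\in\Zz_{\ge0}$. The coefficient of $V$ in $B_S$ is $\epsilon(V)-A_{\Ff_S,B_S}(V)$. Effectivity and the DCC follow.
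\end{proof}

\section{Triviality of the normal class}\label{sec: normal}

The following result is the main part of Theorem \ref{thm: normal}.

\begin{thm}\label{thm: N}
Let $(X,\Ff,B)$ be an lc twisted triple such that $X$ is $\Qq$-factorial klt and $\Sigma(X,\Ff,B)=\emptyset$. Let $X\to Z$ be a birational contraction of relative Picard number one, locally of Fano type, on which $K_\Ff+B$ is negative. Then $N_\Ff\equiv_Z0$.
\end{thm}
\begin{proof}
Suppose not. Let $L$ be a Cartier multiple of $\pm N_\Ff$ which is very ample$/Z$. Let $z\in Z$ be a closed point with positive-dimensional fiber. Shrink $Z$ to an affine neighborhood of $z$, so that $K_X$, $K_\Ff+B$ and the $L_i$ are $\Qq$-linearly equivalent to multiples of $L$. Write $K_\Ff+B\sim_\Qq-cL$ with $c>0$.

\medskip

\noindent\textbf{Step 1}. We lift $\Ff$ to an affine variety on which $\Gm$ acts with a fixed point.

Let $\widehat X\to X$ be the $\Gm$-torsor of $L$. Put
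\[\widehat Z:=\operatorname{Spec}\bigoplus_{j\in\Zz}H^0(X,jL),\qquad Y:=\widehat Z\times T.\]
The algebra is finitely generated by \cite{BCHM10}. Let $\fb$ be the ideal generated in degree one. Then $\widehat X=\widehat Z\setminus V(\fb)$, and $V(\fb)$ has codimension $\ge2$. Sections of negative degree vanish on the fiber over $z$. So $\Gm$ has a fixed point $o\in Y$ over $z$. Let $\Ee$ be the vector field generating this action.

We have $K_Y\sim_\Qq0$, and $Y$ is klt. To see the latter, choose a klt pair $(X,\Theta)$ and a pluriform $\Omega$ of degree $m$ with divisor $-m\Theta$. Multiply $\Omega$ by the $m$-th power of the invariant volume form of $\Gm\times T$. The order of this product at a divisorial valuation $v$ is at least $v|_K(\Omega)$. This is positive unless $v|_K$ is trivial, and in that case the center of $v$ lies in the smooth generic fiber of $Y\to Z$.

The Bott connection lifts $\Ff$ to an invariant foliation of rank $r$ on $\Pp\times_X\widehat X$. Up to isogeny this torsor is $\widehat X\times T$. We obtain a $\Gm$-invariant foliation $\Gg$ on $Y$. If $B_Y$ is the pullback of $B$, then $K_\Gg+B_Y\sim_\Qq0$. Let $Y^\circ\subset\widehat X\times T$ be the part lying over $X\setminus\Sing(X,\Ff,B)$, and let $\widehat I$ be the ideal of $Y\setminus Y^\circ$.

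On $Y^\circ$, the foliation $\Gg$ is regular and $\Ee$ is nowhere tangent to it. Indeed, let $\partial$ be an invariant local section of the bundle $\Ff\cap\ft$. It preserves invariant volume forms. The bracket with $\partial$ sends invariant sections of $\Ff$ into $\Ff\cap\ft$, and kills those of $\Ff\cap\ft$. So $\partial$ kills invariant local generators of $N_\Ff$, and its horizontal lift has no component along the second factor of $\Pp\times_X\widehat X$. On the other hand, $\Ee$ is vertical over $X$ and has such a component.

Let $v$ be a divisorial valuation centered on $Y$, and put $u:=v|_K$. Up to taking a power, a generator of $K_\Gg+B_Y$ has the form $\eta s^c$, where $\eta$ and $s$ generate $K_\Ff+B$ and $L$ at the center of $u$ on $X$. Hence $A_{\Gg,B_Y}(v)\ge A_{\Ff,B}(u)+c\,v(\fb)$. If $I\otimes\Oo_X(jL)$ is globally generated, then $v(\widehat I)\le u(I)+jv(\fb)$. By Theorem \ref{thm: centers}(1), there is $\delta>0$ with
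\begin{equation}\label{eq: margin}
A_{\Gg,B_Y}(v)\ge\delta\,v(\widehat I)\quad\text{for all such }v.
\end{equation}

\medskip

\noindent\textbf{Step 2}. We take an invariant limit of jets of leaves.

Fix $k\gg0$. For $p\in Y^\circ$ and $j\le2k$, let $\fa_j(p)$ be the ideal of functions vanishing to order $\ge j$ at $p$ along the leaf of $\Gg$. It has colength $\binom{j+r-1}{r}$. The closure of the family $(p,\fa_1(p),\dots,\fa_{2k}(p))$ in a product of Hilbert schemes is projective and surjective over $Y$. Its fiber over $o$ has a $\Gm$-fixed point $(\fa_1,\dots,\fa_{2k})$. Every derivation $\partial\in H^0(Y,\Gg)+\Oo(Y)\Ee$ satisfies $\partial\fa_j\subset\fa_{j-1}$.

Independently of $k$, choose finitely many functions $h$ with no common zero on $Y^\circ$, such that for each $h$ there are functions $f_0,\dots,f_r$ and derivations $\partial_0,\dots,\partial_r$ as above with $\partial_if_j=h\delta_{ij}$. Counting dimensions, $\fa_{2k}$ contains $Q(f_0,\dots,f_r)$ for a non-zero polynomial $Q$ of degree at most $d=O(k^{r/(r+1)})$. If $h^aQ(f)\in\fa_j$, then
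\[h^{a+2}\frac{\partial Q}{\partial f_i}(f)=h\,\partial_i\bigl(h^aQ(f)\bigr)-a\,\partial_i(h)\,h^aQ(f)\in\fa_{j-1}.\]
After at most $d$ such operations we get $h^{2d}\in\fa_{2k-d}\subset\fa_k$. So there is $C$, independent of $k$, such that
\begin{equation}\label{eq: count}
v(\fa_k)\le Ck^{r/(r+1)}v(\widehat I)
\end{equation}
for every valuation $v$ centered on $Y$.

\medskip

\noindent\textbf{Step 3}. We find a prime divisor $V$ over $Y$ with $V(\fa_k)>0$ and
\[A_{\Gg,B_Y}(V)\le\frac{r+1}{k}V(\fa_k).\]
For large $k$ this contradicts \eqref{eq: margin} and \eqref{eq: count}.

Choose a smooth pointed curve $(\Gamma,0)$ mapping to the closure of the family, sending $0$ to our fixed point and the generic point into the family itself. It gives a section of $Y\times\Gamma\to\Gamma$ and an ideal $\mathfrak A$ restricting to $\fa_k$ on $Y\times0$. Give $Y\times\Gamma$ the foliation equal to $\Gg$ on each fiber, and the boundary $B_Y\times\Gamma$. Write $A$ for the foliated log discrepancy.

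At the generic point of the section there are regular parameters $x_1,\dots,x_r,y_1,\dots,y_q$ with $\mathfrak A=(y)+(x)^k$. Let $P$ be the weighted blow-up with weights $1$ on the $x_i$ and $k$ on the $y_i$. Derivations along the leaves send the $y_i$ into $(y)+(x)^{k-1}$. Hence $A(P)=r$, while $P(\mathfrak A)=k$. By Lemma \ref{lem: replace}, there is an exceptional divisor $E$ computing an lc threshold at $(o,0)$, such that
\[E(\mathfrak A)>0,\qquad A(E)\le\frac{r+1}kE(\mathfrak A).\]

Extract $E$ near $(o,0)$. It meets the strict transform of $Y\times0$. Let $V$ be a component of the pullback of $E$ to the normalization of this strict transform, and let $e>0$ be its coefficient. Then $V(\fa_k)\ge eE(\mathfrak A)$.

It remains to show that $A_{\Gg,B_Y}(V)\le eA(E)$. At the generic point of the image of $V$, take an equation $f_1$ of a multiple of $E$, and units $f_2,f_3,\dots$ restricting to a transcendence basis on $V$. Let $\eta$ generate $m(K_\Gg+B_Y)$. Each function
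\[g=(d\log f_{i_1}\wedge\dots\wedge d\log f_{i_r}|_\Gg)^m/\eta\]
satisfies $\Div(g)+mA(E)E\ge0$ near that point. So $V(g)\ge-meA(E)$. The foliation is tangent to $Y\times0$, so by Lemma \ref{lem: val}(2) these functions compute $A_{\Gg,B_Y}(V)$. This gives the inequality.
\end{proof}

\begin{cor}\label{cor: finite}
Let $(X,\Ff,B)$ be an lc twisted triple such that $X$ is $\Qq$-factorial klt and $\Sigma(X,\Ff,B)=\emptyset$. Then:
\begin{enumerate}
\item $(X,B)$ is klt.
\item Only finitely many prime divisors $P$ over $X$ have $A_{\Ff,B}(P)<1$ and $\epsilon(P)=1$ for some choice of the $L_i$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) follows from Lemma \ref{lem: val}(4).

For (2), we first show that the center of $P$ lies in $\Sing(X,\Ff,B)$. Outside this set, the image $\overline\Ff$ of $\Ff$ in $T_X$ is a regular foliation, and $A_{\Ff,B}\ge A_{\overline\Ff}$. The divisor $P$ is not $\overline\Ff$-invariant, so a center there would give $A_{\overline\Ff}(P)\ge1$. We may therefore assume that $P$ is exceptional, and we have $a:=A_{\Ff,B}(P)\in(0,1)$.

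By Lemma \ref{lem: replace} and log canonicity, $A_X(P)-\ell_x(P)<1$ at every point of the center. Let $Y\to X$ be the extraction of $P$. It is $\Qq$-factorial, with $\rho(Y/X)=1$. Choose the $L_i$ on $Y$ so that $\epsilon(P)=1$, and let $B_Y$ be the strict transform of $B$. Then $(Y,\Ff_Y,B_Y+(1-a)P)$ is crepant over $X$. By Theorem \ref{thm: centers}(1), it remains lc with $\Sigma=\emptyset$ after a small increase of the coefficient of $P$. So Theorem \ref{thm: N} gives $N_{\Ff_Y}\equiv_X0$. This means that $A_{X,B}(P)=a<1$, and a klt pair has only finitely many such divisors.
\end{proof}

Theorem \ref{thm: normal} follows from Theorems \ref{thm: ray} and \ref{thm: N} and Corollary \ref{cor: finite}(1).

\section{Special termination}\label{sec: special}

Fix an infinite sequence of $D$-flips$/U$, written $X_j\to Z_j\leftarrow X_{j+1}$, where $D$ is a $\Qq$-Cartier $\Qq$-divisor with transforms $D_j$. Let $\Ex_j\subset X_j$ be the flipping locus.

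\begin{defn}
A \emph{shadow} of this sequence consists of the following data for all $j\gg0$: an open set $X_j^\circ\supset\Ex_j$ of $X_j$, a projective morphism $g_j\colon V_j\to X_j^\circ$ from a klt variety, and an lc twisted triple $(V_j,\Gg_j,\Delta_j)$. We require:
\begin{enumerate}
\item $X_j^\circ$ and $X_{j+1}^\circ$ are the preimages of the same open set $Z_j^\circ\subset Z_j$.
\item $g_j(V_j)\not\subset\Ex_j$, and the data for $j$ and $j+1$ are identified over $X_j^\circ\setminus\Ex_j$.
\item There are equivalences $K_{\Gg_j}+\Delta_j\sim_\Qq g_j^*D_j$ compatible with these identifications.
\item The coefficients of all $\Delta_j$ lie in one DCC set.
\item $g_j(V_j)$ meets $\Ex_j$ for infinitely many $j$.
\end{enumerate}
A \emph{persistent center} is a sequence of lc centers $C_j\subset V_j$, $j\gg0$, such that $g_j(C_j)\not\subset\Ex_j$ and $C_{j+1}$ is the strict transform of $C_j$. It is \emph{removable} if $g_j(C_j)\cap\Ex_j=\emptyset$ for $j\gg0$.
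\end{defn}

Deleting the images of a removable center from the $X_j^\circ$ gives another shadow.

Write $A_j:=A_{\Gg_j,\Delta_j}$. On the graph of the $j$-th flip, the difference between the pullbacks of $D_j$ and $D_{j+1}$ is effective, and its support is the preimage of $\Ex_j$. Hence
\begin{equation}\label{eq: monotone}
A_{j+1}(P)\ge A_j(P),\text{ strictly if and only if the center of $P$ lies over }\Ex_j.
\end{equation}
In particular, no lc center of $V_{j+1}$ lies over the flipped locus. Suppose that $S_j\subset V_j$ are finite unions of lc centers which correspond under the identifications in (2). Then the number of components of $S_j$ does not increase, so for $j\gg0$ all components are persistent.

\begin{thm}\label{thm: special}
Suppose that the sequence has a shadow, and choose one with $\dim V_j$ minimal. Then:
\begin{enumerate}
\item Every persistent center is removable.
\item For some $j$ there are a $\Qq$-factorial klt pair $(Y,\Delta)$, birational to $V_j$ and projective over $X_j$, and an infinite $(K_Y+\Delta)$-MMP$/U$. Each step is trivial for $K_Y+\Delta-D_Y$, where $D_Y$ is the pullback of $D_j$.
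\end{enumerate}
\end{thm}
\begin{proof}
\noindent\textbf{Step 1}. We prove (1).

Otherwise, let $(C_j)$ be a non-removable persistent center of least dimension. By Proposition \ref{prop: place}, it is the center of an lc place $P$ which is plt over its generic point. By Theorem \ref{thm: centers}(2), the loci in $C_j$ over which $P$ is not plt are eventually finite unions of persistent centers. These have smaller dimension, so we may remove them.

Now the extractions $Y_j\to V_j$ of $P$ exist, and the pairs $(Y_j,P_j)$ are plt. Apply Lemma \ref{lem: adjunction} to the crepant triples on $Y_j$. Each $P_j$ is of klt type, so $\operatorname{Proj}\bigoplus_{m\ge0}\Oo_{P_j}(-mK_{P_j})$ is a small klt modification of it. Pull the triples back to these modifications. All the constructions are local, so they respect the identifications. We obtain a shadow of smaller dimension, a contradiction.

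\medskip

\noindent\textbf{Step 2}. We show that for $j\gg0$ no divisor on $V_{j+1}$ lies over the flipped locus.

By Step 1 and Theorem \ref{thm: centers}(1), we may assume that $\Sigma(V_j,\Gg_j,\Delta_j)=\emptyset$ for all $j\ge j_0$. Let $P\subset V_{j+1}$ be a prime divisor over the flipped locus. By \eqref{eq: monotone},
\[0\le A_{j_0}(P)\le A_j(P)<A_{j+1}(P)\le\epsilon(P).\]
By Corollary \ref{cor: finite}(2), applied to a small $\Qq$-factorialization of $V_{j_0}$, the divisor $P$ belongs to a fixed finite set. The numbers $1-A_{j+1}(P)$ are coefficients of $\Delta_{j+1}$. By the DCC, each $P$ occurs for only finitely many $j$.

Thus, for $j\gg0$, on a common resolution $W$ of $V_j$ and $V_{j+1}$ we have
\begin{equation}\label{eq: zariski}
D_j|_W=D_{j+1}|_W+F_j,\qquad F_j\ge0\text{ exceptional over }V_{j+1}.
\end{equation}

\medskip

\noindent\textbf{Step 3}. We construct $(Y,\Delta)$ and the first step of the MMP.

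Fix a large $j$, and let $Y^\circ\to V_j$ be a small $\Qq$-factorialization. By Corollary \ref{cor: finite}(1), it is klt with the transform of $\Delta_j$ as boundary. Compactify it over $X_j$, take a log resolution, and give the exceptional divisors coefficients slightly less than $1$. A minimal model over the compactification is a $\Qq$-factorial klt pair $(Y,\Delta)$ whose restriction over $X_j^\circ$ is the given pair on $Y^\circ$.

Let $R$ be a $D_Y$-negative extremal ray of $\overline{NE}(Y/Z_j)$. The divisor $D_Y$ is trivial on all fibers over the complement of the image of $\Ex_j$. So $R$ is the image of an extremal ray $R^\circ$ of $\overline{NE}(Y^\circ/Z_j^\circ)$. All curves in these rays lie over the image of $\Ex_j$, so they do not cover $Y$. By the twisted form of Theorem \ref{thm: ray}, $R^\circ$ has a birational contraction of Fano type. By Theorem \ref{thm: N},
\[(K_Y+\Delta)\cdot R=D_Y\cdot R<0.\]
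Perform the corresponding step of the $(K_Y+\Delta)$-MMP$/Z_j$. It changes $Y$ only over $Z_j^\circ$. There, the twisted triple stays lc, and $\Sigma$ stays empty because log discrepancies strictly increase over the exceptional locus.

\medskip

\noindent\textbf{Step 4}. We iterate.

Repeat the second paragraph of Step 3 as long as $D_Y$ is not nef$/Z_j$. We call this the \emph{$j$-th round}. If it is infinite, we are done. Otherwise, the negativity lemma and \eqref{eq: zariski} show that, at the end of the round, $D_Y$ and $D_{j+1}$ have the same pullback to a common resolution. Since $D_{j+1}$ is ample$/Z_j$, the new variety $Y$ maps to $X_{j+1}$, and we can begin the next round.

By \eqref{eq: monotone}, the $j$-th round is non-empty whenever $g_j(V_j)$ meets $\Ex_j$. So the rounds together form an infinite MMP$/U$.
\end{proof}

\section{Proof of the main theorems}\label{sec: proofs}

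\begin{proof}[Proof of Theorem \ref{thm: main} and Corollary \ref{cor: low}]
We saw in Section \ref{sec: thresholds} that the MMP can be run. An infinite MMP eventually consists of flips, and then $(X_j,\Ff_j,B_j)$ is a shadow of it. Theorem \ref{thm: special}(2) proves case (1).

For case (2) we use Birkar's threshold argument \cite{Bir07}. By hypothesis and Theorem \ref{thm: special}(2), no sequence of flips$/U$ has a shadow of dimension $<n$. So the variety $Y$ given by that theorem may be taken birational over $X_j$. We obtain an infinite sequence of flips of klt pairs $(Y_i,\Delta_i)$, all negative for the transforms $\Gamma_i$ of an effective divisor $\Gamma\sim_{\Qq,U}D_Y$.

Start with $Y_i^\circ=Y_i$. The thresholds $\lct(Y_i^\circ,\Delta_i;\Gamma_i)$ are finite and non-decreasing. By the ACC for lc thresholds \cite{HMX14}, they stabilize at some $\mu$. The triples $(Y_i^\circ,T_{Y_i^\circ},\Delta_i+\mu\Gamma_i)$ form a shadow of minimal dimension for these $(K_Y+\Delta+\mu\Gamma)$-flips. By Theorem \ref{thm: special}(1), we may remove their finitely many lc centers from the $Y_i^\circ$. This strictly increases the threshold. Repeating the process contradicts the ACC.

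The corollary follows from \cite{Kaw92,OAI26}.
\end{proof}

For Theorem \ref{thm: ample} we need two lemmas. The first follows Shokurov \cite{Sho04}. It uses the theorem of \cite{Lan26} that, for a klt pair $(Y,\Delta)$, the function $y\mapsto\mld_y(Y,\Delta)$ is lower semicontinuous on closed points. In particular this function is at most $\dim Y$.

\begin{lem}\label{lem: shokurov}
Let $(Y_i,\Delta_i)$ be a sequence of flips of projective klt pairs, and let $p>0$. There cannot be infinitely many $i$ such that all log discrepancies of $(Y_i,\Delta_i)$ lie in $\frac1p\Zz$.
\end{lem}
\begin{proof}
Suppose otherwise. Let $a_i$ be the least log discrepancy, for $(Y_i,\Delta_i)$, of a divisor whose center lies in the $i'$-th flipping locus for some $i'\ge i$. The sequence $a_i$ is non-decreasing and bounded by $\dim Y_i$, and it lies in $\frac1p\Zz$ infinitely often. So we may assume that $a_i=a$ is constant. Then there is $d$ such that infinitely many flipping loci contain a $d$-dimensional subvariety with mld equal to $a$ at its generic point.

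Consider the closed sets $W_i:=\{y\mid\mld_y(Y_i,\Delta_i)\le a+d\}$. An $e$-dimensional subvariety lies in $W_i$ if and only if the mld at its generic point is at most $a+d-e$. Hence $W_i$ meets the flipping locus in dimension $\le d$, and $W_{i+1}$ meets the flipped locus in dimension $<d$. So the span of the algebraic classes in $H_{2d}(W_i,\Qq)$ surjects onto that in $H_{2d}(W_{i+1},\Qq)$. The kernel is non-zero infinitely often, which is absurd.
\end{proof}

The second lemma adapts the local volume argument of Han, Qi and Zhuang \cite{HQZ25}.

\begin{lem}\label{lem: index}
In the setting of Theorem \ref{thm: ample}, the Cartier indices of Weil divisors are uniformly bounded on all $\Qq$-factorial klt varieties $X'$ obtained by steps of a $(K_\Ff+B+A)$-MMP.
\end{lem}
\begin{proof}
Choose $\delta>0$ such that $(X,\delta G)$ is lc for all $0\le G\sim_\Qq A$. Choose $\tau>0$ such that $(1/\tau-\delta)A-K_X$ is ample. For each $G$ there is an lc pair $(X,\Theta)$ with $\Theta\ge\delta G$ and $\tau(K_X+\Theta)\sim_\Qq A$. The function $A_{\Ff,B}+\tau A_{X,\Theta}$ does not decrease under the MMP. So on $X'$, Lemma \ref{lem: val}(4) gives
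\[(1+\tau)A_{X'}(v)\ge\tau\delta\,v(G').\]

Let $v$ be centered at a closed point of $X'$, and let $n=\dim X$. If $\lambda^n\vol(v)<A^n$, then counting sections gives some $G$ with $v(G')\ge\lambda$. Hence
\[A_{X'}(v)^n\vol(v)\ge\Bigl(\frac{\tau\delta}{1+\tau}\Bigr)^nA^n.\]
By \cite[Corollary 1.4]{XZ21}, a lower bound on local volumes bounds the Cartier indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ample}]
\noindent\textbf{Step 1}. We turn $A$ into a boundary.

Let $mA$ be very ample, let $\mathbb P:=|mA|$, and let $\mathcal A\subset X\times\mathbb P$ be the universal divisor. Consider the pullback foliation on $X\times\mathbb P$, with boundary $B\times\mathbb P+\frac1m\mathcal A$. This triple is lc, because a local equation of $\mathcal A$ is part of a system of fiber coordinates over $X$. Up to a divisor pulled back from $\mathbb P$, its log canonical divisor is the pullback of $K_\Ff+B+A$.

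Apply Theorem \ref{thm: ray} on the product, and restrict $\Theta$ to a general fiber over $\mathbb P$. Doing this at each step shows that the $(K_\Ff+B+A)$-MMP can be run through $\Qq$-factorial klt varieties. Suppose that it does not terminate. Taking products with $\mathbb P$ gives an infinite sequence of flips of lc foliated triples, for which we use the notation of Section \ref{sec: special}. By Lemma \ref{lem: index}, the $D_j$ have bounded Cartier index.

\medskip

\noindent\textbf{Step 2}. We show that each round in the proof of Theorem \ref{thm: special} can be chosen finite.

Run the $j$-th round $Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ with scaling of an ample divisor $H$. This is possible because $D_Y$ agrees with $K_Y+\Delta$ on every $D_Y$-negative extremal ray$/Z_j$, so the usual length bound holds. Suppose that the round is infinite, with scaling numbers $\lambda_i$. If all $\lambda_i>\lambda$ for a rational $\lambda>0$, it is an infinite $(K_Y+\Delta+\lambda H)$-MMP. This contradicts Lemma \ref{lem: index} for $T_Y$ and Lemma \ref{lem: shokurov}. So $\lambda_i\to0$.

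By \eqref{eq: zariski}, $F_j$ is the negative part of the pullback of $D_Y$ over $Z_j$. For any $\delta>0$, the negative part of the pullback of $D_Y+\lambda_iH$ is therefore at least $(1-\delta)F_j$ when $i\gg0$. Hence the first $i$ steps increase the log discrepancy of each divisor $E$ by at least $(1-\delta)E(F_j)$.

Fix a sufficiently divisible $b>0$, and a very ample system on $X_{j+1}$ equivalent$/Z_j$ to $bD_{j+1}$. Its pullback plus $bF_j$ induces a system $\mathcal M_i$ of Weil divisors on $Y_i$, equivalent$/Z_j$ to $bD_{Y_i}$. It satisfies $E(\mathcal M_i)\le b\delta E(F_j)$ for all $E$. Put $d:=\dim Y$. As $(Y,\Delta)$ is klt, it follows that $(Y_i,\Delta_i+(d+1)\mathcal M_i)$ is lc for $i\gg0$. By \cite[Theorem 18.22]{Kol92}, at most $d$ $\Qq$-Cartier components of coefficient one pass through a point of an lc pair. So $d+1$ general members of $\mathcal M_i$ have no common point. Thus $D_{Y_i}$ is nef$/Z_j$, a contradiction.

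\medskip

\noindent\textbf{Step 3}. We conclude the proof.

We now have an infinite $(K_Y+\Delta)$-MMP made of finite rounds. Since each step is trivial for $K_Y+\Delta-D_Y$, log discrepancies change by the same amount as the pullback of $D_Y$. At the end of each round, $D_Y$ is the pullback of some $D_j$. So at these stages all log discrepancies have a common denominator. This contradicts Lemma \ref{lem: shokurov}.
\end{proof}

\section{Further discussions}\label{sec: further}

Theorem \ref{thm: main} is a reduction. It does not prove termination of ordinary flips, and its hypothesis cannot be dropped without doing so. However, the hypothesis involves the dimension of $X$, whereas one expects foliated flips to be governed by the dimension of the leaves.

\begin{ques}
Does termination of klt flips in dimension $\le r$ imply termination for lc foliations of rank $r$ on klt varieties of any dimension?
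\end{ques}

Adjunction in Lemma \ref{lem: adjunction} preserves the rank. So the proof of Theorem \ref{thm: special} reduces this question to twisted foliations of rank $r$ with $\Sigma=\emptyset$ near the flipping loci.

\end{document}
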